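\documentclass[oneside,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\nul}{\operatorname{nul}}
\newcommand{\cro}{\operatorname{cr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\spt}{\operatorname{spt}}

\begin{document}

\title{Multiplicity and index of the $p$-widths of a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that each $p$-width of a closed Riemannian surface is the total length of a system of closed geodesics in which no hyperbolic geodesic is repeated. For bumpy metrics, if the system has no repetitions, then its Morse index plus its number of crossings equals $p$. In particular, the $p$-width of a negatively curved surface is attained by distinct primitive closed geodesics with exactly $p$ crossings.
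\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian surface. Its volume spectrum $\omega_1\le\omega_2\le\cdots$ consists of the min-max values of length over $p$-sweepouts by mod 2 cycles (Gromov \cite{Gromov}, Guth \cite{Guth}). By Liokumovich--Marques--Neves \cite{LMN} and Chodosh--Mantoulidis \cite{CM}, it obeys the Weyl law
\begin{equation}\label{weyl}
\lim_{p\to\infty}\omega_p\,p^{-1/2}=\sqrt{\pi\operatorname{area}(M)}.
\end{equation}

To find a width one first needs a regularity theorem, which gives a list of candidates, and then a way to choose among them. Aiex \cite{Aiex} followed this plan for nearly round ellipsoids, and Donato \cite{Donato} for the disk and nearly round ellipses. In both papers the second step leaves cases open. For an ellipse with axes $d<D$, for instance, \cite{Donato} shows that $\omega_3,\omega_4\in\{2d,d+D,2D\}$. On closed surfaces the first step was completed in \cite{CM}: every width has the form $\sum m_i\,\ell(\gamma_i)$ with $\gamma_i$ closed geodesics. This led to the full spectrum of the round sphere \cite{CM}, and flat tori have since been treated by Sun \cite{Sun}. For a general metric two questions remain. Which multiplicities $m_i$ occur, and how is $p$ read off from the geodesics?

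In dimensions $3$ to $7$ the generic answers are multiplicity one (Chodosh--Mantoulidis \cite{CM20} in dimension three, Zhou \cite{Zhou}) and index equal to $p$ (\cite{CM20}, Marques--Neves \cite{MN}). Surfaces behave differently. Marx-Kuo, Sarnataro and Stryker \cite{MKSS1} found open sets of metrics on $S^2$ for which $\omega_p$ is attained only by $p$ copies of one geodesic. They also showed that the index plus the number of intersections is at most $p$ \cite{MKSS2}.

The aim of this article is to prove the form of these two theorems that survives in dimension two (Theorem \ref{main}): \textit{for every metric, $\omega_p$ is attained by closed geodesics among which the hyperbolic ones have multiplicity one. If the metric is bumpy and no geodesic is repeated, then}
$$p=\text{Morse index}+\text{number of crossings}.$$
So for a bumpy metric only elliptic geodesics can be repeated, and by \cite{MKSS1} this does happen. The same rule defines the generators of embedded contact homology \cite{Hutchings}, although we make no use of that theory. In negative curvature both questions are answered for all $p$ (Corollary \ref{negative}). We do not obtain an index formula when an elliptic geodesic is repeated, and we do not treat surfaces with boundary.

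We work with the sine-Gordon approximation of \cite{CM}. From Zhou \cite{Zhou} we take the idea of detecting multiplicity through a prescribed curvature term. His sheets are ordered, whereas strands on a surface may cross and exchange places. We therefore push at a single point of the geodesic. Barriers control the two outermost strands at that point, and the Poincar\'e map carries all strands around the rest of the geodesic. If this map is hyperbolic and the point is well chosen, the strands must coincide. A balance of forces then shows that there is only one. For the index we decompose an arbitrary variation into an inner variation, one unstable mode at each crossing, and a coercive remainder. The new inequality here is $p\le{}$index${}+{}$crossings. For embedded limits an estimate of this kind is in \cite{CM20}.

Section \ref{sec2} collects definitions and the results that we quote. Section \ref{sec3} proves the multiplicity statement for generic metrics, and Section \ref{sec4} computes the index. In Section \ref{sec5} we pass to arbitrary metrics. Section \ref{sec6} (Appendix) contains an inequality for four-ended solutions.

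\section{Preliminaries}\label{sec2}

We write $K$ for the Gauss curvature. Fermi coordinates $(s,y)$ along a geodesic are those in which $g=(1-Ky^2+O(y^3))\,ds^2+dy^2$, with $K=K(s,0)$.

\subsection{Systems of closed geodesics}

A closed geodesic is \textit{hyperbolic} if its linearized Poincar\'e map has trace of absolute value greater than $2$. A metric is \textit{bumpy} if all closed geodesics, including iterates, are nondegenerate.

\begin{definition}
A \textit{geodesic system} is a finite sum $\Gamma=\sum m_i\gamma_i$, where the $\gamma_i$ are distinct unoriented primitive closed geodesics and $m_i\in\mathbb Z_+$. Its length is $\ell(\Gamma)=\sum m_i\ell(\gamma_i)$. If all $m_i=1$, we put
$$\ind(\Gamma)=\sum_i\ind(\gamma_i),\qquad \cro(\Gamma)=\sum_{x\in M}\binom{n_x}{2},$$
where $n_x$ is the number of branches of $\Gamma$ through $x$.
\end{definition}

Distinct branches are transverse, so $\cro(\Gamma)$ is unchanged by $C^1$-small perturbations. We need only the following properties of the widths, together with Theorem \ref{minmax}(ii).

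\begin{theorem}[\cite{CM}]\label{cm}
The width $\omega_p(M,g)$ depends continuously on $g$ and is the length of a geodesic system.
\end{theorem}

Let $\mathcal G$ be the set of bumpy metrics for which the lengths of the primitive closed geodesics are linearly independent over $\mathbb Q$, and no three branches of closed geodesics meet at a point. For $g\in\mathcal G$ there is exactly one system $\Gamma_p(g)$ of length $\omega_p(M,g)$.

\begin{lemma}\label{generic}
The set $\mathcal G$ is dense in the $C^\infty$ topology. If $g\in\mathcal G$ and $g'$ is close to $g$, then the continuation of $\Gamma_p(g)$ is the only $g'$-geodesic system of length $\omega_p(M,g')$.
\end{lemma}

\begin{proof}
Bumpy metrics are generic \cite{Anosov}, and so is the absence of triple points \cite{MKSS1}. For a bumpy metric there are finitely many closed geodesics below a given length, and those of nearby metrics are their continuations. Conformal changes near simple points vary their lengths independently. Hence each integer relation fails on an open dense set, and Baire's theorem gives density. For $g\in\mathcal G$, the finitely many systems of length at most $\omega_p+1$ have distinct lengths. The second claim now follows from Theorem \ref{cm}.
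\end{proof}

A \textit{net} is a finite sum of geodesic segments such that, at each point, the unit tangents of the segments issuing from it add up to zero.

\begin{lemma}\label{sard}
Let $\phi\ge0$ be smooth, $g_t=e^{2t\phi}g$ and $L>0$. For almost every small $t$, every $g_t$-net of length $L$ is contained in $\{\phi=0\}$.
\end{lemma}

\begin{proof}
Subdivide the segments so that they are short. There are countably many combinatorial types of nets. For each of them, length is a smooth function $\ell(t,z)$ of $t$ and the vertices $z$, nets are the zeros of $\partial_z\ell$, and $\partial_t\ell$ is the integral of $\phi$ over the segments. The set $\{\ell=L,\ \partial_t\ell>0\}$ is a smooth hypersurface, on which nets are critical points of the function $t$. Apply Sard's theorem.
\end{proof}

Let $\gamma$ be a closed geodesic of length $\ell$, parametrized from $x=\gamma(0)$. Write normal Jacobi fields as functions $Y$, and use the same normal vector at $s=0$ and at $s=\ell$. The Poincar\'e map at $x$ is
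\begin{equation}\label{poincare}
\begin{pmatrix}Y(\ell)\\Y'(\ell)\end{pmatrix}=\begin{pmatrix}a&b\\c&d\end{pmatrix}\begin{pmatrix}Y(0)\\Y'(0)\end{pmatrix},\qquad ad-bc=1.
\end{equation}

\begin{lemma}\label{point}
If $\gamma$ is hyperbolic, then $(a+d)b>0$ for $x$ in a nonempty open subset of $\gamma$.
\end{lemma}

\begin{proof}
Changing the sign of the matrix does not affect the claim. So we may work with the periodic equation $Y''+KY=0$, even if $\gamma$ is one-sided. Take solutions $Y_\pm$ with multipliers $\mu^{\pm1}$, where $|\mu|>1$, and with $Y_+'Y_--Y_+Y_-'=1$. At $x=\gamma(s)$ we have $a+d=\mu+\mu^{-1}$ and $b=(\mu-\mu^{-1})Y_+(s)Y_-(s)$. Thus we need $Y_+/Y_->0$ somewhere. This quotient has derivative $Y_-^{-2}$. If $Y_-$ has a zero, the quotient tends to $+\infty$ just before it. Otherwise the quotient is increasing and is multiplied by $\mu^2>1$ over a period, so it is positive.
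\end{proof}

\subsection{The sine-Gordon energy}

Let $W(t)=\frac2{\pi^2}\cos^2\frac{\pi t}2$ on $[-1,1]$. Extend it to a smooth even function with $W''$ bounded and $W'(t)\ge c(t-1)$ for $t\ge1$, where $c>0$. Put $\sigma=\int_{-1}^1\sqrt{2W}$, and let $H$ solve $H'=\sqrt{2W(H)}$, $H(0)=0$. Then $H''/H'=-\tanh$ and $\int H'^2=\sigma$. For a function $u$ define
$$e=\frac\ep2|\nabla u|^2+\frac{W(u)}\ep,\qquad \xi=e-\ep|\nabla u|^2,\qquad T=e\,g-\ep\,du\otimes du,$$
and $E_\ep(u)=\int_Me$. The \textit{energy measure} is $\sigma^{-1}e\,dA$. Critical points of $E_\ep$ solve
\begin{equation}\label{sg}
-\ep\Delta u+\ep^{-1}W'(u)=0.
\end{equation}
If $|u|<1$, then at distance $d$ from $\{|u|\le3/4\}$ we have the standard decay estimate
\begin{equation}\label{decay}
1-|u|+\ep|\nabla u|+\ep^2|\nabla^2u|\le Ce^{-cd/\ep}.
\end{equation}

For an even functional $\mathcal F$ on $H^1(M)$, let $c_p(\mathcal F)=\inf_A\max_A\mathcal F$. Here $A$ runs over the compact symmetric subsets of $H^1(M)\setminus\{0\}$ such that the class of the double cover $A\to A/\pm$ has nonzero $p$-th cup power.

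\begin{theorem}\label{minmax}
{\normalfont(i) (\cite{LS,Ghoussoub}; see \cite{GG}.)} Let $\mathcal F$ be even, $C^2$ and bounded below, with Hessians that are compact perturbations of a coercive form. Assume the Palais--Smale condition and $c_p(\mathcal F)<\mathcal F(0)$. Then some critical point $u$ at level $c_p(\mathcal F)$ has $\ind(u)\le p\le\ind(u)+\nul(u)$.

{\normalfont(ii) (\cite{GG,Dey}; see \cite[Section 2]{CM}.)} $c_p(E_\ep)\to\sigma\,\omega_p(M,g)$ as $\ep\to0$.
\end{theorem}

\begin{theorem}\label{conv}
Consider solutions of \eqref{sg} on an open surface, with $\ep\to0$, $|u|<1$ and locally bounded energy, for metrics that converge smoothly. Along a subsequence the following holds.
\begin{itemize}
\item[(i)] {\normalfont(\cite{HT,Guaraco})} The energy measures converge to the weight of a stationary integral $1$-varifold $V$. Also $\xi\to0$ in $L^1_{loc}$, and $\sigma^{-1}T\to\tau\otimes\tau\,\|V\|$, where $\tau$ is the unit tangent. Off the support, $u\to\pm1$ locally uniformly. The multiplicity is odd exactly where this sign changes.
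\item[(ii)] {\normalfont(\cite[Section 3]{CM})} If the metric is fixed and the indices are bounded, then $V$ is locally a finite sum of geodesics without endpoints.
\item[(iii)] {\normalfont(\cite{Wang})} Where $V$ is a single geodesic of multiplicity one, $\{u=0\}$ is a graph converging to it in $C^1$, and $\{|u|\le3/4\}$ lies within $O(\ep)$ of this graph. The $\ep$-rescalings of $u$ at nodal points converge smoothly to $\pm H(y)$, with $y$ normal to the geodesic.
\end{itemize}
\end{theorem}

The proof of (ii) in \cite{CM} is local; it is used in this local form in \cite[Section 3]{CC}. On $M$ we also have the monotonicity formula \cite{HT,Guaraco}: if $\mu$ is the energy measure of a solution, then $e^{Cr}\mu(B_r(x))/r+Cr$ is nondecreasing for small $r$, with $C$ independent of $\ep$.

\begin{theorem}[\cite{WW,LW}]\label{four}
Let $U$ solve $\Delta U=W'(U)$ on $\mathbb R^2$, with $|U|<1$ and finite index. Suppose that its blow-down is a pair of transverse lines of multiplicity one. Then $U$ has four ends, along each of which it converges exponentially to $\pm H$ of the signed distance to a line. Its index is one, and its bounded Jacobi fields are spanned by $\partial_1U$ and $\partial_2U$.
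\end{theorem}

\section{Phase Transitions with a Forcing Term}\label{sec3}

\subsection{A barrier}

Let $\Psi(t)=\frac4{\pi^2}\sin\frac{\pi t}2$. Then $\Psi'=\sqrt{2W}$ on $[-1,1]$ and $\Psi(\pm1)=\pm\sigma/2$. For $|f|\le1$ consider on $M$ the equation
\begin{equation}\label{forced}
-\ep\Delta u+\ep^{-1}W'(u)=f\,\Psi'(u).
\end{equation}
This form of the forcing, and the change of variables below, are familiar from front propagation; see \cite{BSS}. For every vector field $X$, a solution satisfies
\begin{equation}\label{stress}
\int\langle T,\nabla X\rangle=-\int f\,X(\Psi(u))=\int\Psi(u)\dv(fX).
\end{equation}

Let $\ep$ be small and $u\not\equiv\pm1$. Since $|\Psi'(t)|\le\big||t|-1\big|$, the maximum principle gives $|u|\le1$. Then $|\Delta(1\pm u)|\le C\ep^{-2}(1\pm u)$. Harnack's inequality and gradient estimates at scale $\ep$ give $|u|<1$ and $\ep|\nabla u|\le C\sqrt{2W(u)}$. In particular
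\begin{equation}\label{pot}
e\le C\,W(u)/\ep .
\end{equation}
Write $u=H(z/\ep)$. Then $|\nabla z|\le C$ and
\begin{equation}\label{zeq}
-\Delta z-\ep^{-1}\tanh(z/\ep)\,(1-|\nabla z|^2)=f.
\end{equation}

Now take a sequence of solutions with $\ep\to0$, with $f_\ep\to f$ uniformly, and with energies bounded and bounded away from zero. Along a subsequence $z\to z_0$ uniformly. We call $S=\{z_0=0\}$ the \textit{interface}. Off $S$, the energy density tends to zero and $u\to\operatorname{sign}z_0$. In an open set where all $f_\ep$ vanish, $S$ is the support of the limit measure, by Theorem \ref{conv}(i) and \eqref{decay}.

\begin{lemma}\label{barrier}
Let $\Omega\subset\{z_0>0\}$ be open, with smooth boundary near a point $x\in\partial\Omega\cap S$. Then the curvature of $\partial\Omega$ at $x$, taken positive for convex $\Omega$, is at least $f(x)$.
\end{lemma}

\begin{proof}
Suppose not. Let $d$ be the signed distance to $\partial\Omega$, positive in $\Omega$. After shrinking $\Omega$, there is a closed ball $B$ centered at $x$ on which $-\Delta d<f$, and such that $z_0>0$ on $B\cap\overline\Omega\setminus\{x\}$. Choose $t_0,c_0>0$ so that $z_0\ge2c_0$ on
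$$(\partial B\cap\{d\ge-2t_0\})\cup(B\cap\{d\ge t_0\}).$$
Let $\beta:(-t_0,\infty)\to(-\infty,c_0)$ be smooth and increasing, with $\beta(t)=t$ near $0$ and $\beta(t)\to-\infty$ as $t\to-t_0$. We also require $\beta'\ge1$ for $t<0$ and $\beta'\le1$ for $t>0$. Put $\beta=-\infty$ on $(-\infty,-t_0]$.

Consider the functions $\beta(d+t)$ for $-2t_0\le t\le t_0$, with $\ep$ small. All of them are less than $z$ on $\partial B$. The first is less than $z$ on $B$, and the last exceeds $z$ at $x$. So one of them touches $z$ from below at an interior point. There \eqref{zeq} gives
$$f_\ep\le-\beta'\Delta d-\beta''-\ep^{-1}\tanh(\beta/\ep)(1-\beta'^2),$$
and the last term is nonpositive. Since $z$ is bounded, we may assume that the argument of $\beta$ converges to some $t_1>-t_0$. If $\beta'(t_1)\ne1$, the last term tends to $-\infty$, which is impossible. If $\beta'(t_1)=1$, then $\beta''(t_1)=0$, and we get $f\le-\Delta d$ at a point of $B$. This is again a contradiction.
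\end{proof}

\subsection{Hyperbolic geodesics are not repeated}

\begin{theorem}\label{mult}
If $g\in\mathcal G$, then every hyperbolic geodesic of $\Gamma_p(g)$ has multiplicity one.
\end{theorem}

\begin{proof}
Write $\Gamma=\Gamma_p(g)$ and $L=\ell(\Gamma)$. Let $\gamma$ be a hyperbolic component, of length $\ell$ and multiplicity $m$. By Lemma \ref{point} there is a simple point $x=\gamma(0)$ of $\Gamma$ at which $(a+d)b>0$.

\medskip
\textbf{Step 1:} \textit{Removing other nets.}

Take $\phi\ge0$ that vanishes exactly on $\Gamma$, and to infinite order there. For the metrics $e^{2t\phi}g$, the system $\Gamma$ keeps its length and its Poincar\'e maps. By Lemmas \ref{generic} and \ref{sard} we may replace $g$ by one of these metrics and assume the following: $\omega_p=L$, the only geodesic system of length $L$ is $\Gamma$, and every net of length $L$ is supported in $\Gamma$.

\medskip
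\textbf{Step 2:} \textit{A perturbed min-max problem.}

Use Fermi coordinates along $\gamma$ centered at $x$. Fix $\eta,\zeta\in C_c^\infty(-1,1)$ with $\eta\ge0$, $\int\eta=1$, $0\le\zeta\le1$ and $\zeta=1$ near $0$, such that
$$t_*:=\frac\sigma4\Big(\int_0^1\zeta-\int_{-1}^0\zeta\Big)>0.$$
Let $G$ be smooth and even, with $G(0)=0$, $|G'|\le1$ and $G'=1$ on $[t_*,\infty)$. For small $r>0$ put $\eta_r(s)=r^{-1}\eta(s/r)$, $h_r=\eta_r(s)\zeta(y/r)$ and
$$\mathcal F(u)=E_\ep(u)-r^3\,G\Big(r^{-1}\int_Mh_r\Psi(u)\Big).$$
This functional is even and $|\mathcal F-E_\ep|\le Cr^3$. For small $\ep$ it satisfies the hypotheses of Theorem \ref{minmax}(i), because $W$ grows quadratically, $\Psi$ has bounded derivatives, and $E_\ep(0)\to\infty$. We obtain critical points $u$ of index at most $p$ with $\sigma^{-1}E_\ep(u)=L+O(r^3)+o_\ep(1)$. They solve \eqref{forced} with
$$f_\ep=r^2\,G'\Big(r^{-1}\int h_r\Psi(u)\Big)\,h_r .$$

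Let $\ep\to0$ with $r$ fixed. We get a measure $\mu_r$, an interface $S_r$, and a forcing term $f=\vartheta_r\,r^2h_r$ with $|\vartheta_r|\le1$. Outside $\overline B_{2r}(x)$, the functions $u$ solve \eqref{sg} and have index at most $p$. By Theorem \ref{conv}(ii), $\mu_r$ is there a sum of closed geodesics and of geodesic arcs with endpoints on $\partial B_{2r}(x)$. Their lengths are bounded below, so their number is bounded independently of $r$.

\medskip
\textbf{Step 3:} \textit{The limit as $r\to0$ is $\Gamma$.}

Along a sequence $r\to0$, these curves converge smoothly to closed geodesics and to geodesic loops based at $x$. No mass concentrates at $x$. To see this, apply \eqref{stress} to the radial field at $x$, cut off between the radii $\varrho$ and $2\varrho$, where $\varrho\ge3r$ is small. We have $\tr T=2W/\ep$, which controls $e$ by \eqref{pot}. Hence
$$\mu_r(B_\varrho(x))\le C\mu_r(\overline B_{2\varrho}(x)\setminus B_\varrho(x))+C\varrho\le C\varrho .$$
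So the limit has length $L$. Since $|f|\le Cr$, it is a net by \eqref{stress}. By Step 1 it is supported in $\Gamma$. As $x$ is a simple point, the loops are covers of $\gamma$. The limit is therefore a geodesic system of length $L$, and so it equals $\Gamma$.

Consequently $S_r\to\Gamma$ in Hausdorff distance. Moreover, over any compact subinterval of $(0,\ell)$, the part of $\mu_r$ that runs along $\gamma$ consists of $m$ geodesic graphs $y_1,\dots,y_m$, possibly repeated, which tend to zero. Put
$$N=r^2+\max_i\big(|y_i(\ell/2)|+|y_i'(\ell/2)|\big).$$
Along a subsequence $r^2/N\to\theta\in[0,1]$, and $y_i/N$ converges to a Jacobi field $Y_i$ on $[0,\ell]$. If $\theta=0$, then some $Y_i$ is nonzero. For small $s\ne0$ define
$$Y^+(s)=\max_iY_i(s)\quad(s>0),\qquad Y^+(s)=\max_iY_i(\ell+s)\quad(s<0),$$
and define $Y^-$ in the same way with minima. We use the sign convention of \eqref{poincare}.

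\medskip
\textbf{Step 4:} \textit{The outermost strands.}

We claim that $Y^\pm$ extend continuously to $s=0$, and that the jumps of their derivatives satisfy
\begin{equation}\label{jumps}
[(Y^+)']\ge\theta,\qquad [(Y^-)']\le\theta .
\end{equation}

Fix a box $D=\{|s|\le\delta,\ |y|\le\delta\}$ that meets $\Gamma$ only in $\{y=0\}$. Take $\delta$ so small that $[-\delta,\delta]$ contains no conjugate points and carries a positive solution of $w''+Kw=-1$. Replacing $u$ by $-u$ if necessary, assume that $z_0>0$ in the part of $D$ above $S_r$. The region above the graph of a $C^2$-small function $\psi$ has boundary curvature
\begin{equation}\label{curv}
\psi''+K\psi+O(\|\psi\|_{C^1}\|\psi\|_{C^2}).
\end{equation}

Suppose that $f\ge\iota\,r^2\eta_r(s)$ on $S_r\cap D$, where $\iota=\pm1$. This always holds with $\iota=-1$. Fix $-\delta\le s_-<0<s_+\le\delta$. Let $\psi_r$ solve $\psi_r''+K\psi_r=\iota\,r^2\eta_r$ on $[s_-,s_+]$, with the heights of the top of $S_r$ as boundary values. Then $\|\psi_r\|_{C^1}\le CN$ and $\|\psi_r\|_{C^2}\to0$. Let $t\ge0$ be minimal such that $S_r\cap D$ lies below $\psi_r+tw$ over $[s_-,s_+]$. By Step 3, $t\to0$. If $t>0$, there is an interior point of contact, and Lemma \ref{barrier} and \eqref{curv} give $0\le-t+o(N+t)$. Therefore
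\begin{equation}\label{below}
y\le\psi_r(s)+o(N)\quad\text{on }S_r\cap D\cap\{s_-\le s\le s_+\}.
\end{equation}
With $\iota=-1$, the same argument applies to the bottom of $S_r$, whatever the sign of $z_0$ below it. In particular
\begin{equation}\label{thin}
S_r\cap D\subset\{|y|\le CN\}.
\end{equation}

If $\theta>0$, then $N=O(r^2)$. By \eqref{thin}, $\zeta(y/r)=1$ on $S_r\cap D$, and the limit of the argument of $G$ is at least $2t_*-o(1)$. So $\vartheta_r=1$, and we may take $\iota=1$ for the top. If $\theta=0$, the value of $\iota$ has no effect in the limit.

Now divide \eqref{below} by $N$. We find that $Y^+$ lies below the solution of $\psi''+K\psi=\theta\delta_0$ that agrees with it at $s_\pm$. Letting $s_-\to0$, and then separately $s_+\to0$, shows that the one-sided limits of $Y^+$ at $0$ agree. Taking $s_\pm=\pm s$ gives
$$Y^+(0)\le\tfrac12\big(Y^+(s)+Y^+(-s)\big)-\tfrac12\theta s+O(s^2).$$
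This is the first inequality in \eqref{jumps}. The second follows in the same way from the estimate for the bottom.

\medskip
\textbf{Step 5:} \textit{The strands coincide.}

Put $P_i=Y_i(0)$ and $Q_i=Y_i(\ell)$. By Step 4, both families have maximum $Y^+(0)$ and minimum $Y^-(0)$. Let $\Lambda=Y^+(0)-Y^-(0)$. By \eqref{poincare},
$$Y_i'(0)=\frac{Q_i-aP_i}b,\qquad Y_j'(\ell)=\frac{dQ_j-P_j}b .$$
So \eqref{jumps} provides indices $i,j,i',j'$ such that
$$\frac{Q_i+P_j-(a+d)Y^+(0)}b\ \ge\ \theta\ \ge\ \frac{Q_{i'}+P_{j'}-(a+d)Y^-(0)}b .$$
Subtracting and using $(a+d)b>0$, we get $2\Lambda\ge|a+d|\,\Lambda$. Since $\gamma$ is hyperbolic, $\Lambda=0$.

As $b\ne0$, all the $Y_i$ equal one Jacobi field $Y$. It satisfies $Y(0)=Y(\ell)$ and, by \eqref{jumps}, $Y'(0)-Y'(\ell)=\theta$. If $\theta=0$, then $Y$ would be a nonzero periodic Jacobi field, which is impossible. Hence $\theta>0$.

\medskip
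\textbf{Step 6:} \textit{Balance of forces.}

Let $J''+KJ=0$ with $J(0)=1$ and $J'(0)=0$, and put $X_0=J\,\partial_y-J'y\,\partial_s$. The symmetric part of $\nabla X_0$ is $O(y^2)$. Apply \eqref{stress} to $X=\chi(s)X_0$, where $\chi\in C_c^\infty(-\delta,\delta)$ equals $1$ near $0$, with a further cutoff in $y$ far from $\gamma$. Let $\ep\to0$.

On the left side, the term $\chi\langle T,\nabla X_0\rangle$ contributes $O(N^2)$ by \eqref{thin}. The term containing $\chi'$ is supported on the geodesic graphs, whose unit tangents satisfy $\langle\tau,X_0\rangle=Jy_i'-J'y_i+O(N^2)$. The Wronskian of $J$ and $Y$ equals $Y'(0)$ for $s>0$ and $Y'(\ell)$ for $s<0$. So the left side is $-\sigma m\theta N+o(N)$.

On the right side, $\Psi(u)$ tends to a constant $\pm\sigma/2$ above the strip \eqref{thin}, and likewise below it. By the divergence theorem, each of these two regions contributes at most $\frac\sigma2r^2(1+o(1))$ in absolute value. Inside the strip $\partial_yf=0$, so $|\dv(fX)|\le C(r+N)$. Thus the strip contributes $o(N)$.

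Dividing by $\sigma N$ gives $m\theta\le\theta$. Therefore $m=1$.
\end{proof}

\section{The Index of a Solution with Crossings}\label{sec4}

In this section $\Gamma$ is a system of nondegenerate closed geodesics of multiplicity one, whose only multiple points are the double points $q_1,\dots,q_k$. We consider solutions $u=u_\ep$ of \eqref{sg} on $M$, with $|u|<1$ and bounded index, whose energy measures converge to $\Gamma$ along a sequence $\ep\to0$. We pass to subsequences freely. Put
$$Q(\varphi)=\int_M\ep|\nabla\varphi|^2+\frac{W''(u)}\ep\varphi^2,\qquad I(F)=\int_\Gamma F'^2-KF^2 .$$
Here $F$ is a normal field along the immersed curves of $\Gamma$, so it has two values at each double point.

\begin{theorem}\label{index}
For small $\ep$, we have $\nul(u)=0$ and $\ind(u)=\ind(\Gamma)+k$.
\end{theorem}

\subsection{Structure near a double point}

Let $\mathbf C_j$ be the pair of lines tangent to $\Gamma$ at $q_j$.

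\begin{lemma}\label{structure}
There are points $q_j^\ep\to q_j$ such that, at all scales $\ep\ll r\ll1$, the rescaled energy measures centered at $q_j^\ep$ converge to $\mathbf C_j$. The functions $u(q_j^\ep+\ep\,\cdot)$ converge smoothly to a solution $U_j$ as in Theorem \ref{four}.
\end{lemma}

\begin{proof}
We omit $j$ and use normal coordinates at $q$. Consider a blow-up at scales $\ep\ll r\ll1$, with centers tending to $q$. It is a stationary integral varifold in the plane. Its density ratios are at most $2$, by monotonicity, and it has no triple junction, by the parity statement in Theorem \ref{conv}(i). So if it has a singular point, it is a cone made of four balanced rays. In every case it consists of at most two lines.

Fix $\kappa>0$, small compared with the angles of $\mathbf C$. Call $(x,r)$ \textit{good} if $r\ge R_0\ep$ and the energy measure, rescaled by $r$ at $x$, is $\delta_0$-close to $\mathbf C$ on $B_2$. For $\delta_0$ small and $R_0$ large, two things hold. First, for a good pair, $\{|u|\le3/4\}\cap B_{3r/2}(x)$ lies within $\kappa r$ of $x+\mathbf C$, by Theorem \ref{conv}(i). Second, two lines that are $\delta_0$-close to $\mathbf C$ meet in $B_\kappa$.

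Choose $r_0\to0$ so slowly that the blow-ups at $q$ at scales $r_0\le r\ll1$ equal $\mathbf C$. Take a maximal chain of good pairs $(x_n,r_n)$, $0\le n\le n_*$, with
$$x_0=q,\qquad r_n=2^{-n}r_0,\qquad |x_{n+1}-x_n|\le2\kappa r_n .$$
In each of the four sectors of $\mathbf C$, join the points at distance $r_n$ from $x_n$ in the direction of the bisector. The resulting curves separate four legs, and their $n$-th segments have distance at least $cr_n$ from $\{|u|\le3/4\}$.

Apply $\dv T=0$ to a coordinate vector field on one leg, cut off at the scales $r_0$ and $r_n$. If $r_n/\ep\to\infty$, the flux through the separating curves tends to zero by \eqref{decay}. The error coming from the metric is $O(r_0^2)$. So the leg has the same limiting direction at both scales. Hence every blow-up along the chain with $r_n/\ep\to\infty$ is a translate of $\mathbf C$.

If $r_{n_*}/\ep\to\infty$, we could prolong the chain by recentering at the crossing point of the last blow-up. So $r_{n_*}=O(\ep)$, and we put $q^\ep=x_{n_*}$. A blow-up at $q^\ep$ at an intermediate scale is a translate of $\mathbf C$. Its crossing point is the origin, since otherwise the blow-ups at slightly smaller scales would contain no crossing. Finally, the limit $U$ has finite index, and its blow-down is $\mathbf C$ by a diagonal argument.
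\end{proof}

Let $\rho$ be the minimum of $1$ and the distance to $\{q_1^\ep,\dots,q_k^\ep\}$. By Lemma \ref{structure}, Theorem \ref{conv}(iii) applies at scale $\rho$ wherever $\rho/\ep\to\infty$. Thus, for $R$ large and $\ep$ small, the nodal set in $\{\rho\ge R\ep/2\}$ consists of graphs $y=y_\ep(s)$ of small slope, in the Fermi coordinates of $\Gamma$. Put $\rho_s=\rho(s,y_\ep(s))$ and consider the \textit{slices}
$$\{(s,y):|y-y_\ep(s)|<2\alpha\rho_s\},\qquad \rho_s\ge R\ep/2 .$$
The constant $\alpha\le1/4$ is fixed so small that the slices are disjoint. Given $\delta>0$, Theorem \ref{conv}(iii) and \eqref{decay} show that, for $R$ large and then $\ep$ small, on every slice
\begin{equation}\label{slice}
\int\big(\ep u_s^2+\ep^3|\nabla u_s|^2+|\xi|\big)dy\le\delta,\qquad\Big|\int\ep u_y^2\,dy-\sigma\Big|\le\delta .
\end{equation}
Moreover, $u$ is $C^2$-close at scale $\ep$ to $\pm H((y-y_\ep)/\ep)$, and $e\le C\ep^{-1}e^{-c|y-y_\ep|/\ep}$. Outside the slices, $W''(u)\ge1/2$ on $\{\rho\ge R\ep\}$.

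\subsection{Inner variations}

For a vector field $X$ write $B=\nabla X$, so that $Bv=\nabla_vX$. Then
\begin{align}
Q(Xu)&=\int\ep\big(|B^T\nabla u|^2-K(Xu)^2\big)+\xi\,\big(2\det B-K|X|^2\big),\label{inner}\\
-Q(Xu,\psi)&=\int\big(\ep\langle\nabla u,\nabla\psi\rangle+\ep^{-1}W'(u)\psi\big)\tr B-\ep\langle(B+B^T)\nabla u,\nabla\psi\rangle.\label{cross}
\end{align}
The first is the second inner variation formula (compare \cite{Le,Gaspar}). To obtain it, expand $E_\ep(u\circ\exp(tX)^{-1})$ to second order and use $B^2-(\tr B)B=-(\det B)\,\mathrm{Id}$. For the second, differentiate the first inner variation $\int\langle T,\nabla X\rangle$ with respect to $u$ in the direction $\psi$. Both formulas extend to $X\in H^1$ by approximation. We use the norms
$$\|\psi\|^2=\int\ep|\nabla\psi|^2+\ep^{-1}\psi^2,\qquad |\psi|_*^2=\int\frac{\ep\,\psi^2}{(\rho+\ep)^2}.$$
Since $|W'|\le C\sqrt W$, formula \eqref{cross} gives
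\begin{equation}\label{crude}
|Q(Xu,\psi)|\le C\Big(\int_{\spt\psi}e\,|\nabla X|^2\Big)^{1/2}\|\psi\| .
\end{equation}

Call a $C^1$ vector field $Z$ on $M$ \textit{admissible} if $\langle\nabla_\nu Z,\nu\rangle=0$ along $\Gamma$, where $\nu$ is the unit normal. By \eqref{inner} and Theorem \ref{conv}(i),
\begin{equation}\label{limit}
Q(Zu)\to\sigma I(Z^\perp)\quad\text{for admissible }Z .
\end{equation}

Every smooth normal field $F$ with $F'=0$ at the double points is $Z^\perp$ for an admissible $Z$, depending linearly on $F$. Indeed, by transversality there is a smooth $Z_0$ with $Z_0^\perp=F$ and $\nabla Z_0(q_j)=0$. Subtract from it the field $\langle\nabla_\nu Z_0,\nu\rangle(s)\,y\,\partial_y$, cut off in $y$ at a scale proportional to the distance from the double points. This correction is $C^1$, because its coefficient vanishes at those points.

\begin{lemma}\label{edges}
There are $c,C>0$ with the following property. Fix $\delta>0$ and a finite dimensional normed space $\mathcal Z$ of admissible fields. Let $R$ be large and then $\ep$ small. To each $\varphi\in H^1(M)$ that vanishes on $\{\rho<R\ep\}$ one can assign linearly a normal field $F\in H^1$ and a function $\psi$, which together determine $\varphi$, such that
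\begin{itemize}
\item[(i)] $|F|\le\delta\|F\|_{H^1}$ at the double points;
\item[(ii)] $|\varphi|_*^2\le C(\|F\|_{H^1}^2+\|\psi\|^2)$;
\item[(iii)] $Q(Zu+\varphi)\ge\sigma I(Z^\perp+F)+c\|\psi\|^2-\delta(|Z|^2+\|F\|_{H^1}^2)$ for all $Z\in\mathcal Z$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\chi=\chi_0((y-y_\ep)/\alpha\rho_s)$, where $\chi_0\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$. Put $v=\chi u_y$ and decompose
$$\varphi=F(s)\,v+\psi,\qquad\int\psi v\,dy=0\ \text{ on each slice}.$$
We set $F=0$ where $\rho_s<R\ep/2$. On each branch through $q_j$, the field $F$ vanishes at a point that tends to $q_j$, which gives (i). Hardy's inequality gives $\int F^2/\rho_s^2\le C\|F\|^2_{H^1}$, and (ii) follows.

The operator $-d^2/dt^2+W''(H)$ is nonnegative, with kernel spanned by $H'$, and it has a spectral gap. Applying this on each slice, and using $W''(u)\ge1/2$ outside the slices, we get
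\begin{equation}\label{gap}
Q(\psi)\ge2c\|\psi\|^2 .
\end{equation}

Now $Zu+\varphi=Xu+\psi$ with $X=Z+F\chi\,\partial_y$. Write $A=|Z|+\|F\|_{H^1}$. Below, $o(1)$ tends to zero when first $\ep\to0$ and then $R\to\infty$. On a slice, compare $B=\nabla X$ with the matrix
$$B_0(s)=\nabla Z(s,0)+F'(s)\,\partial_y\otimes ds,$$
taken with constant entries in the Fermi frame. We claim that
\begin{equation}\label{freeze}
\int_{\text{slices}}e\,|B-\chi B_0|^2+\int_{\text{complement}}e\,|B|^2=o(1)A^2 .
\end{equation}
Indeed, $\nabla\partial_y=O(|y|)$, and the energy concentrates on $\{y=0\}$. The terms supported where $\chi\ne1$ on a slice carry a factor $e^{-c\rho_s/\ep}$, and those containing $\nabla\chi$ are controlled by Hardy's inequality. On the complement $X=Z$, and the total energy there tends to zero. This proves \eqref{freeze}.

The $yy$-entry of $B_0$ vanishes, because $Z$ is admissible. Its entry $\langle B_0\partial_s,\partial_y\rangle$ is $(Z^\perp+F)'$. So \eqref{inner}, \eqref{slice} and \eqref{freeze} give
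\begin{equation}\label{diag}
Q(Xu)=\sigma I(Z^\perp+F)+o(1)A^2 .
\end{equation}

In \eqref{cross} we may replace $B$ by $\chi B_0$ and discard the terms containing $u_s$. By \eqref{freeze} and \eqref{slice}, this costs $o(1)A\|\psi\|$. What remains is the integral over $s$ of two terms, each multiplied by entries of $B_0(s)$:
$$\int\chi\big(\ep u_y\psi_y+\ep^{-1}W'(u)\psi\big)dy\qquad\text{and}\qquad\int\ep\,v\,\psi_s\,dy .$$
Integrating by parts and using \eqref{sg}, the first equals $\int\ep\big(\chi(\Delta u-u_{yy})-\chi_yu_y\big)\psi\,dy$. By the orthogonality of $\psi$ and $v$, the second equals $-\int\ep\,v_s\psi\,dy$. By \eqref{slice}, both are $o(1)(\int\ep^{-1}\psi^2dy)^{1/2}$. Hence $|Q(Xu,\psi)|=o(1)A\|\psi\|$. Together with \eqref{gap} and \eqref{diag}, this proves (iii).
\end{proof}

\subsection{Proof of Theorem \ref{index}}

Let $Q_j(w)=\int_{\mathbb R^2}|\nabla w|^2+W''(U_j)w^2$. For a function $\varphi$ on $M$, write $\varphi^j=\varphi(q_j^\ep+\ep\,\cdot)$. On functions supported in a fixed rescaled ball, $\ep^{-1}Q(\varphi)$ converges to $Q_j(\varphi^j)$.

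\medskip
\textit{The lower bound.} This part gives the inequality of \cite{MKSS2} in our setting. Normal fields with $F'=0$ at the double points are dense in $H^1$. So there is a space of admissible fields, of dimension $\ind(\Gamma)$, on which $I(Z^\perp)$ is negative definite. For each $j$ take a compactly supported negative direction of $Q_j$, transplant it to $M$, and normalize it in $\|\cdot\|$. It is supported in a ball of energy $O(\ep)$. By \eqref{crude}, its $Q$-product with $Zu$ is $O(\ep^{1/2})$. With \eqref{limit}, this shows that $\ind(u)\ge\ind(\Gamma)+k$.

\medskip
\textit{The upper bound.} By Lemma \ref{coercive} there are $c_0>0$ and $\eta_{j0},\eta_{j1},\eta_{j2}\in C_c^\infty(\mathbb R^2)$ such that $\eta_{j1},\eta_{j2}$ are $L^2$-dual to $\partial_1U_j,\partial_2U_j$, and
\begin{equation}\label{core}
Q_j(w)\ge c_0\int\frac{w^2}{(1+|x|)^2}
\end{equation}
for all compactly supported $w$ orthogonal to these three functions. Fix admissible fields $Z_a$, linear in $a=(a_j)\in\bigoplus T_{q_j}M$, with $Z_a(q_j)=a_j$. Let $\delta>0$ be small. Take $R$ as in Lemma \ref{edges}, and so large that $B_R$ contains the supports of all the $\eta_{ji}$.

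Let $\varphi\in H^1(M)$. Since $\ep(Z_au)^j\to a_j\cdot\nabla U_j$, there is a unique $a$ such that $\varphi_0=\varphi-Z_au$ satisfies $\varphi_0^j\perp\eta_{j1},\eta_{j2}$ for all $j$. We impose on $\varphi$ the $k$ linear conditions $\varphi_0^j\perp\eta_{j0}$.

For $R'$ large, a logarithmic cutoff gives functions with $\chi_1^2+\chi_2^2=1$ and $\chi_2\ge0$, such that $\chi_1=1$ on $\{\rho\le R\ep\}$, $\chi_1=0$ on $\{\rho\ge R'\ep\}$, and
$$|\nabla\chi_1|^2+|\nabla\chi_2|^2\le\delta(\rho+\ep)^{-2}.$$
Put $\varphi_i=\chi_i\varphi_0$. Then $|\varphi_0|_*^2=|\varphi_1|_*^2+|\varphi_2|_*^2$ and $Q(\varphi_0)\ge Q(\varphi_1)+Q(\varphi_2)-\delta|\varphi_0|^2_*$. Also $\varphi_0-\varphi_2=\frac{\chi_1}{1+\chi_2}\varphi_1$, so \eqref{crude} gives
$$|Q(Z_au,\varphi_0-\varphi_2)|\le C(R'\ep)^{1/2}|a|\,\|\varphi_1\| .$$
By \eqref{core}, for small $\ep$ we have $Q(\varphi_1)\ge\frac{c_0}2|\varphi_1|_*^2+c'\|\varphi_1\|^2$, with $c'=c'(R')>0$. Apply Lemma \ref{edges} to $\varphi_2$, obtaining $F$ and $\psi$, and put $Y=Z_a^\perp+F$. For $\delta$ small, and then $\ep$ small, these estimates add up to
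\begin{equation}\label{total}
Q(\varphi)\ge\sigma I(Y)+\tfrac c2\|\psi\|^2+\tfrac{c'}2\|\varphi_1\|^2-C\delta\big(|a|^2+\|F\|_{H^1}^2\big),
\end{equation}
with $C$ independent of $\delta$.

The two normal components of $Z_a$ at $q_j$ determine $a_j$. So Lemma \ref{edges}(i) gives $|a|+\|F\|_{H^1}\le C\|Y\|_{H^1}$. We impose $\ind(\Gamma)$ further linear conditions on $\varphi$, namely that $Y$ be orthogonal to the negative eigenspace of $I$. Since $\Gamma$ is nondegenerate, $I(Y)\ge c''\|Y\|_{H^1}^2$ for a fixed $c''>0$. For $\delta$ small, the right side of \eqref{total} is then positive unless $a$, $F$, $\psi$ and $\varphi_1$ all vanish, that is, unless $\varphi=0$.

Thus $Q$ is positive definite on a subspace of codimension at most $\ind(\Gamma)+k$. Hence $\ind(u)+\nul(u)\le\ind(\Gamma)+k$, and the theorem follows. \hfill$\Box$

\section{The Widths of a Closed Surface}\label{sec5}

\begin{theorem}\label{main}
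Let $(M,g)$ be a closed connected Riemannian surface and $p\ge1$. There is a geodesic system $\Gamma=\sum m_i\gamma_i$ with $\ell(\Gamma)=\omega_p(M,g)$ such that
\begin{itemize}
\item[(i)] $m_i=1$ whenever $\gamma_i$ is hyperbolic;
\item[(ii)] if $g$ is bumpy and all $m_i=1$, then $\ind(\Gamma)+\cro(\Gamma)=p$.
\end{itemize}
\end{theorem}

\begin{proof}
First let $g\in\mathcal G$ and $\Gamma=\Gamma_p(g)$. Then (i) is Theorem \ref{mult}. For (ii), Theorem \ref{minmax} gives solutions of \eqref{sg} with $\ind(u)\le p\le\ind(u)+\nul(u)$, whose energies tend to $\sigma\omega_p$. By Theorem \ref{conv}(ii), their energy measures converge along a subsequence to a geodesic system of length $\omega_p$. This system must be $\Gamma$, and Theorem \ref{index} gives (ii).

For an arbitrary metric, take $g_n\in\mathcal G$ converging smoothly to $g$. The components of $\Gamma_p(g_n)$, listed with repetition, have lengths bounded above and below, and their number is bounded. Along a subsequence they converge to closed $g$-geodesics, which may be multiply covered. Their sum is a system $\Gamma$ of length $\omega_p(M,g)$.

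Let $\gamma$ be a hyperbolic component of $\Gamma$. All its iterates are nondegenerate. So for large $n$, the only closed $g_n$-geodesic near the $j$-fold cover of $\gamma$ is the $j$-fold cover of the continuation $\gamma^n$ of $\gamma$. It follows that $\gamma$ has the same multiplicity in $\Gamma$ as $\gamma^n$ has in $\Gamma_p(g_n)$. Since $\gamma^n$ is hyperbolic, this multiplicity is one.

If $g$ is bumpy, the same argument applies to every component, so $\Gamma_p(g_n)$ is the continuation of $\Gamma$. The index and the number of crossings are preserved under this continuation, which proves (ii).
\end{proof}

\begin{corollary}\label{negative}
Suppose that $(M,g)$ has negative curvature. For every $p\ge1$ there is a finite set $\Gamma_p$ of distinct primitive closed geodesics such that
$$\ell(\Gamma_p)=\omega_p(M,g)\qquad\text{and}\qquad\cro(\Gamma_p)=p .$$
Moreover, $\cro(\Gamma_p)/\ell(\Gamma_p)^2\to1/(\pi\operatorname{area}(M))$ as $p\to\infty$.
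\end{corollary}

\begin{proof}
All closed geodesics are hyperbolic and have index zero, so $g$ is bumpy. Apply Theorem \ref{main} and \eqref{weyl}.
\end{proof}

\section{Appendix}\label{sec6}

Let $U$ be as in Theorem \ref{four}. Put $L_U=-\Delta+W''(U)$ and $Q_U(w)=\int wL_Uw$.

\begin{lemma}\label{coercive}
There are $c_0>0$ and $\eta_0,\eta_1,\eta_2\in C_c^\infty(\mathbb R^2)$, with $\int\eta_i\,\partial_jU=\delta_{ij}$ for $i,j\in\{1,2\}$, such that
$$Q_U(w)\ge c_0\int\frac{w^2}{(1+|x|)^2}$$
for every compactly supported $w\in H^1$ orthogonal to $\eta_0,\eta_1,\eta_2$.
\end{lemma}

\begin{proof}
Choose any $\eta_1,\eta_2$ dual to $\partial_1U,\partial_2U$. Take $w_0\in C_c^\infty$ with $Q_U(w_0)<0$, and put $\eta_0=L_Uw_0$. Since the index is one, $Q_U\ge0$ on compactly supported functions orthogonal to $\eta_0$.

The proof of Lemma \ref{edges} applies to the four ends of $U$, with $\ep=1$, $K=0$ and $Z=0$. The metric is now flat, so the only errors involving $F$ itself come from the cutoff, and Hardy's inequality bounds them by $o(1)\int F'^2$. Thus, for $R$ large and $w=Fv+\psi$ compactly supported outside $B_R$,
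\begin{equation}\label{exterior}
Q_U(w)\ge c\Big(\int F'^2+\|\psi\|_{H^1}^2\Big)\ge c_1\int\frac{w^2}{(1+|x|)^2}.
\end{equation}

If the lemma fails, there are compactly supported $w_n\perp\eta_0,\eta_1,\eta_2$ with $\int w_n^2(1+|x|)^{-2}=1$ and $Q_U(w_n)\to0$. Take cutoffs with $\chi_1^2+\chi_2^2=1$, where $\chi_1=1$ on $B_R$ and $\chi_1=0$ outside $B_{2R}$. Then
$$Q_U(\chi_1w_n)+Q_U(\chi_2w_n)\le C\int_{B_{2R}}w_n^2+o(1).$$
Together with \eqref{exterior}, this gives $1\le C\int_{B_{2R}}w_n^2+o(1)$, and it bounds $Q_U(\chi_2w_n)$. The same inequality at larger radii bounds $w_n$ in $H^1_{loc}$. So a subsequence converges weakly to some $w\ne0$, and $\chi_2w=Fv+\psi$ with $F'\in L^2$ and $\psi\in H^1$.

By the Cauchy--Schwarz inequality for $Q_U$ on $\eta_0^\perp$, we have $Q_U(w_n,w')\to0$ for every test function $w'\perp\eta_0$. Also $Q_U(w_n,w_0)=0$. Hence $L_Uw=0$.

We show that $w$ is bounded. It has polynomial growth, by elliptic estimates. On an end, use coordinates $(s,y)$ in which $U$ is exponentially close to $\pm H(y)$. From $L_Uw=0$ and $H'''=W''(H)H'$, the function
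$$s\longmapsto\int w(s,y)\,H'(y)\,\chi_0(y/\alpha s)\,dy$$
has exponentially decaying second derivative. It differs from $\pm\sigma F(s)$ by an exponentially small term. So $F$ is asymptotically affine, and it is bounded because $F'\in L^2$. As $\psi\in L^2$, elliptic estimates show that $w$ is bounded.

By Theorem \ref{four}, $w$ is a linear combination of $\partial_1U$ and $\partial_2U$. It is orthogonal to $\eta_1$ and $\eta_2$, so $w=0$. This is a contradiction.
\end{proof}

\end{document}
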